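\documentclass[12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ze}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\half}{\tfrac12}

\title[The stationary true self-avoiding walk]{The exponent $2/3$ for the stationary
true self-avoiding walk with site repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the true self-avoiding walk on $\ze$ in the original form of Amit, Parisi and
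Peliti: time is discrete and the walk is repelled by the sites it has visited. We start it
from its stationary local time profile and prove, for every strength of the repulsion, that
its mean square displacement after $n$ steps is of exact order $n^{4/3}$. This exponent was
known for variants of the walk whose local times are Markovian in space, a property that the
original model lacks. The proof bounds the mean square displacement of an auxiliary
walk which may turn only at every second site, and then shows that restoring the other turns
costs a constant factor. The flat initial profile remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A self-repelling walk is pushed away from the places where it has spent much time. The basic
example is the \emph{true self-avoiding walk} (TSAW) of Amit, Parisi and Peliti \cite{APP}.
Fix $\beta>0$ and an initial profile $\ell_0:\ze\to\ze$. Let $X_0=0$, let
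$\ell_n(x)=\ell_0(x)+\#\{1\le k\le n:X_k=x\}$, and let
\begin{equation}\label{eq:tsaw}
\p\big[X_{n+1}=X_n\pm1\,\big|\,\ell_0,X_0,\dots,X_n\big]
=\frac{e^{-\beta\ell_n(X_n\pm1)}}{e^{-\beta\ell_n(X_n+1)}+e^{-\beta\ell_n(X_n-1)}}.
\end{equation}
It has been predicted since 1983 that $X_n$ is of order $n^{2/3}$ \cite{Pi}. Heuristically,
the profile $\ell_n$ is as rough as a random walk, so that it takes $R^{3/2}$ steps to fill
the valleys in an interval of length $R$. We prove this prediction in the stationary regime.

\subsection{Self-repelling walks in one dimension}

There have been two approaches to the exponent $2/3$.

The first one modifies the model so that a Ray--Knight theorem holds. T\'oth \cite{T} counted
visits to bonds instead of sites. The local times at suitable stopping times then form a
Markov chain in the space variable, and he obtained limit theorems on the scale $n^{2/3}$.
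T\'oth and Werner \cite{TW} constructed the limiting process, and Kosygina and Peterson
\cite{KP} proved convergence to it. T\'oth and Vet\H{o} \cite{TV} treated a continuous-time
walk with site repulsion which also has this Markov structure. For \eqref{eq:tsaw} the
structure is lost, since the decisions taken at $x$ depend on those taken at both $x-1$ and
$x+1$. Walks of this kind are discussed by Erschler, T\'oth and Werner \cite{ETW}.

The second approach starts from a stationary profile and uses resolvent estimates. In this
way Tarr\`es, T\'oth and Valk\'o \cite{TTV} showed that the mean square displacement of the
self-repelling Brownian polymer lies between $t^{5/4}$ and $t^{3/2}$, in the sense of Laplace
transforms. The method needs no Ray--Knight theorem, but neither bound reaches the
conjectured $t^{4/3}$.

We know of no earlier proof of superdiffusivity for the walk \eqref{eq:tsaw}, nor of matching
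bounds for a self-repelling walk in this class without a Ray--Knight description.

\subsection{Summary of results}

For the stationary profile, described in Section~\ref{sec:model}, we prove that
\[
c\,n^{4/3}\le \esp[X_n^2]\le C\,n^{4/3}\qquad\text{for all }n\ge1.
\]
The bounds hold at every time and for every $\beta>0$, with no logarithmic loss. We also show
that the range of the walk is of order $n^{2/3}$ with high probability.

Lemma~\ref{lem:CVTV} is a form of the covariance-to-variance reduction which Deuschel, Moreno Flores and
Orenshtein \cite{DMO} used to prove aging for stationary KPZ models. We borrow the
following ideas. Obtaining an exponent from two relations between moments in a stationary
model goes back to Cator and Groeneboom \cite{CG} and Bal\'azs and Sepp\"al\"ainen \cite{BS}.
Transferring it from a solvable model through the resolvent was done for exclusion processes
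by Quastel and Valk\'o \cite{QV}. The martingale decomposition is that of Kipnis and Varadhan
\cite{KV}, with a backward martingale as in \cite{LZ}. Lemmas~\ref{lem:RK} and~\ref{lem:cell}
adapt T\'oth's analysis \cite{T}. Gaussian stationary profiles appear in \cite{ETW,TTV}, and
the link between self-repulsion and lifted Markov chains appears in \cite{Ma}.

The main new step is Proposition~\ref{prop:flip}. The two walks that we compare do not have
comparable Dirichlet forms, because the solvable one has infinitely many additional conserved
parities. We show that its resolvent depends only weakly on them.

\subsection{A warm up}\label{sec:warm}

Throughout, $\lambda\in(0,1)$, $\theta=1-\lambda$, and $\vartheta$ is a random variable,
independent of everything else, with $\p[\vartheta=n]=\lambda\theta^{n-1}$ for $n\ge1$. We use
the following identity, which parallels the reduction of \cite{DMO}.

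\begin{lemma}\label{lem:CVTV}
Let $(Y_n)_{n\ge0}$ have $Y_0=0$ and stationary centered increments
$s_k=Y_{k+1}-Y_k\in\{\pm1\}$. Then
\[
\sum_{k\ge0}\theta^k\,\Cov(s_0,s_k)=\frac12+\frac\lambda2\,\esp[Y_\vartheta^2].
\]
\end{lemma}

\begin{proof}
Let $V(n)=\Var\,Y_n$. By stationarity, $2\Cov(Y_m,Y_n)=V(m)+V(n)-V(n-m)$ for $m\le n$. Hence
$2\Cov(s_0,s_k)=V(k+1)-2V(k)+V(k-1)$ for $k\ge1$. Multiply by $\theta^k$, sum, and use
$V(1)=1$.
\end{proof}

For our auxiliary walk, an excursion decomposition bounds the left-hand side by
$1+C\lambda^{1/3}\esp|Y_\vartheta|$. The lemma then forces
$\esp[Y_\vartheta^2]\le C\lambda^{-4/3}$, which is the exponent $2/3$. The remaining work is
to pass from that walk to the TSAW.

The constants $c,C>0$ depend only on $\beta$ and may change from line to line. We write
$\|\cdot\|$ for $L^2$ norms.

\section{The models and the results}\label{sec:model}

\subsection{The true self-avoiding walk}

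Let $\nu$ be the law on $\ze$ with $\nu(k)\propto e^{-\beta k^2/2}$. Take a function
$\varphi:\ze\to\ze$ with $\varphi(0)=0$ and i.i.d.\ increments of law $\nu$. Lower it by one
on one of the half-lines $\{x>0\}$, $\{x<0\}$, chosen by a fair coin. We call the result the
\emph{stationary profile}. Let $R_n=\max_{k\le n}|X_k|$.

\begin{theorem}\label{thm:main}
Let $\beta>0$ and let $\ell_0$ be the stationary profile. For all $n\ge1$,
\[
c\,n^{4/3}\le\esp[X_n^2]\le\esp[R_n^2]\le C\,n^{4/3}.
\]
\end{theorem}

\begin{corollary}\label{cor:range}
Let $\ell_0$ be the stationary profile, or have i.i.d.\ increments of law $\nu$. Then the laws
of $n^{-2/3}R_n$, $n\ge1$, are tight in $(0,\infty)$, and $\log R_n/\log n\to2/3$ almost
surely.
\end{corollary}

To exhibit the stationarity, let $\sigma_n=X_{n+1}-X_n$ and
\[
\varphi_n(x)=\ell_n(x)+\one\{\sigma_n(x-X_n)>0\},\qquad
\zeta_n(x+\half)=\varphi_n(x)-\varphi_n(x+1).
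\]
The state seen from the walker is $\omega_n=(\sigma_n,\zeta_n(X_n+\cdot))$. It belongs to
$\{\pm1\}\times\ze^{\ze+1/2}$. On this space let $\mu$ be the law under which $\sigma$ is
uniform and the $\zeta(x)$ are i.i.d.\ with law $\nu$, independent of $\sigma$. For
$\omega=(\sigma,\zeta)$ define
\[
\omega^*=(-\sigma,\ \zeta+\sigma\one_{\{-1/2,\,1/2\}}),\qquad
Z(\omega)=\sigma+\zeta(-\half)+\zeta(\half),\qquad p(z)=\frac1{1+e^{-\beta z}}.
\]
The \emph{flip} $\omega\mapsto\omega^*$ is an involution which preserves $Z$. Let $\omega^\pm$
be the element of $\{\omega,\omega^*\}$ with direction $\pm1$, and set
\[
Sf(\sigma,\zeta)=f(\sigma,\zeta(\cdot+\sigma)),\qquad
\Pi f(\omega)=p(Z)f(\omega^+)+(1-p(Z))f(\omega^-).
\]

\begin{lemma}\label{lem:stat}
On $L^2(\mu)$, the operator $S$ is unitary and $\Pi$ is an orthogonal projection. The process
$(\omega_n)$ is a Markov chain with transition operator $P=S\Pi$. If $\ell_0$ is the
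stationary profile, then every $\omega_n$ has law $\mu$.
\end{lemma}

\subsection{The diluted walk}

The \emph{diluted walk} is the chain with transition operator $P_0=S^2\Pi$. It makes two steps
between consecutive opportunities to turn, and it also preserves $\mu$. It sees $\zeta$ only
through the sums
\[
G_j=\zeta(2j-\half)+\zeta(2j+\half),\qquad j\in\ze.
\]
We call $G_j$ the \emph{value} of \emph{cell} $j$. Under $\mu$ the values are i.i.d.\ with law
$\gamma=\nu*\nu$. For $y\in\ze$, let $\gamma_y$ be $\gamma$ conditioned on the parity class of
$y$. On that class $\gamma_y(y')\propto e^{-\beta y'^2/4}$, so $\gamma_y$ is symmetric.

When the walker arrives with direction $\sigma$ at a cell of value $G$, a \emph{collision}
takes place. Put $Z=G+\sigma$. The walker leaves with direction $\sigma'=+1$ with probability
$p(Z)$ and $\sigma'=-1$ otherwise, and the value becomes $Z-\sigma'$. This is a version of
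T\'oth's walk. The rule and the law $\mu$ are invariant under the reflection which reverses
space and changes the signs of $\sigma$ and of all values. The parity of each value is
conserved.

Regarding $\sigma$ as a function of $\omega$, define
\[
g=\sum_{k\ge0}\theta^kP_0^k\sigma,\qquad h=S\Pi g.
\]
In the next two statements, and in their proofs, $\lambda\le\lambda_0$ for a small constant
$\lambda_0=\lambda_0(\beta)<1/2$.

\begin{proposition}\label{prop:diluted}
We have $\lambda\|g\|^2+\|g-\Pi g\|^2\le C\lambda^{-1/3}$.
\end{proposition}

\begin{proposition}\label{prop:flip}
We have $\|h-\Pi h\|\le C\,(1+\|g-\Pi g\|)$.
\end{proposition}

\begin{rk}
The quantity $\|g-\Pi g\|$ measures the effect of a turn that the diluted walk can make. The
quantity $\|h-\Pi h\|$ measures the effect of a turn between two cells, which only the TSAW
can make. Such a turn changes the parities of both cells.
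\end{rk}

\section{Open problems}

\subsection{The flat profile}
The walk of \cite{APP} is usually started from $\ell_0\equiv0$. The same exponent is expected
in that case, but our proof uses stationarity throughout and does not cover it.

\subsection{Scaling limit and aging}
We do not prove a limit theorem. If $n^{-4/3}\esp[X_n^2]$ converges, then the argument of
\cite{DMO} shows that, for $a\ge1$, the correlation of $X_n$ and $X_{\lfloor an\rfloor}$ tends
to $(1+a^{4/3}-(a-1)^{4/3})/(2a^{2/3})$.

\subsection{Other interactions}
Our dilution uses the independence of the stationary increments. It does not apply as it
stands to the Brownian polymers of \cite{TTV} or to the other walks of \cite{ETW}.

\section{Proofs for the true self-avoiding walk}

\subsection{Space-time stationarity}

\begin{proof}[Proof of Lemma~\ref{lem:stat}]
The operator $S$ is unitary because the law of $\zeta$ is shift invariant. The ratio of the
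$\mu$-weights of $\omega^+$ and $\omega^-$ is $e^{\beta Z}$. Hence $\Pi$ is the conditional
expectation given the unordered pair $\{\omega,\omega^*\}$.

Since $\ell_{n+1}=\ell_n+\one_{\{X_{n+1}\}}$, we have
$\ell_{n+1}+\one\{\sigma_n(\cdot-X_{n+1})>0\}=\varphi_n$. Thus $\zeta_{n+1}=\zeta_n$ if
$\sigma_{n+1}=\sigma_n$. If $\sigma_{n+1}=-\sigma_n$, then $\sigma_n$ is added to $\zeta_n$ at
the two points $X_{n+1}\pm\half$. Moreover $Z(\omega_n)=\ell_n(X_n-1)-\ell_n(X_n+1)$, so
\eqref{eq:tsaw} chooses the direction $+1$ with probability $p(Z)$. This identifies the
transition operator.

Finally, let $(\sigma,\zeta)$ have law $\mu$, and let $\varphi(0)=0$ and
$\varphi(x)-\varphi(x+1)=\zeta(x+\half)$. Then $\ell_0=\varphi-\one\{\sigma\,\cdot>0\}$ is the
stationary profile. It carries the same information as $\{\omega,\omega^*\}$. Given $\ell_0$,
the direction $\sigma$ is therefore distributed as in \eqref{eq:tsaw}. So $\omega_0$ has law
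$\mu$, and $P$ preserves $\mu$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of the upper bound, assuming Propositions~\ref{prop:diluted}
and~\ref{prop:flip}]
Let $\omega'_k$ be the state after the $k$-th step and before the new direction is chosen, so
that $f(\omega_k')=Sf(\omega_{k-1})$. It has law $\mu$. We have
$\sigma=g-\theta P_0g=g-\theta Sh$ and $P^2g=S\Pi h$. Therefore
\[
\sigma_{2k}=\big[g(\omega_{2k})-g(\omega_{2k+2})\big]
+\big[g(\omega_{2k+2})-P^2g(\omega_{2k})\big]
-(h-\Pi h)(\omega'_{2k+1})+\lambda h(\omega'_{2k+1}).
\]
We sum over $0\le k<m$. The first terms telescope. The second terms are martingale
differences. Since $\|h\|=\|\Pi g\|$, their variance is
\[
\|g\|^2-\|\Pi h\|^2=\|g-\Pi g\|^2+\|h-\Pi h\|^2.
\]
The third terms are orthogonal. Indeed, for every $f\in L^2(\mu)$,
\[
\esp\big[(h-\Pi h)(\omega_j')f(\omega_j)\big]=\langle h-\Pi h,\Pi f\rangle=0,
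\]
and given $\omega_j$ the future is independent of $\omega_j'$. For $m\ge1/\lambda_0$ and
$\lambda=1/m$, the two propositions give
\[
\Big\|\sum_{k<m}\sigma_{2k}\Big\|\le3\|g\|+\sqrt m\,\big(\|g-\Pi g\|+2\|h-\Pi h\|\big)
\le Cm^{2/3}.
\]
By stationarity, $\sum_{k<m}\sigma_{2k+1}$ has the same law. Hence $\|X_n\|\le Cn^{2/3}$ for
all $n$. For $n=2^J$, dyadic chaining and stationarity give
\[
\|R_n\|\le\sum_{j=0}^J2^{j/2}\|X_{2^{J-j}}\|\le Cn^{2/3}\sum_{j\ge0}2^{-j/6}.
\]
Other values of $n$ follow because $R_n$ is nondecreasing.
\end{proof}

The lower bound follows from the upper bound and the next lemma.

\begin{lemma}
Let $\chi$ be the variance of $\nu$. For all $n\ge1$,
\[
n^2\le\esp[X_n^2]\,\big(1+2\chi+2\chi\,\esp R_n\big).
\]
\end{lemma}

\begin{proof}
Flips conserve the sum of $\sigma$ and the $\zeta(x)$. Hence
$Q=\sigma_k+\sum_{|x|<2n+2}\zeta_k(x)$ does not depend on $k\le n$. Let $Q_k$ be the same
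expression with the window $|x-X_k|<2n+2$. By Lemma~\ref{lem:stat},
$\esp[\sigma_kQ_k]=\Var\,\sigma_k=1$. The two windows differ only at points with $|x|>n+1$.
There $\zeta_k=\zeta_0$ is centered and independent of $(X_k,\sigma_k)$. Thus
$\esp[\sigma_kQ]=1$, and summing over $k<n$ gives $\esp[X_nQ]=n$.

Realize the walk using i.i.d.\ uniform variables. Let $\mathcal G_r$ be generated by these,
by $\sigma_0$, and by $\zeta_0(x)$ for $|x|<r+1$. Then
$M_r=\sigma_0+\sum_{|x|<r+1}\zeta_0(x)$ is a $(\mathcal G_r)$-martingale and $Q=M_{2n+1}$.
Moreover $R_n\le n$ is a stopping time and $X_n$ is $\mathcal G_{R_n}$-measurable. Hence
$n=\esp[X_nM_{R_n}]$. Wald's identity gives $\esp[M_{R_n}^2]=1+\chi(2\esp R_n+2)$, and we
conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
The two laws for the increments of $\ell_0$ are mutually absolutely continuous, so it suffices
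to treat the stationary one. Suppose that $R_n\le r$, where $r\ge1$ is an integer. Then
$\ell_n-\ell_0$ has sum $n$ over $[-r,r]$ and vanishes at $r+1$. So either $\ell_0$ or
$\ell_n(X_n+\cdot)$ oscillates by at least $n/(4r+2)$ on $[-2r-1,2r+1]$. By
Lemma~\ref{lem:stat}, each of these profiles is within $1$ of a random walk with step law
$\nu$. Therefore
\[
\p[R_n\le r]\le Ce^{-cn^2/r^3}.
\]
Together with $\esp[R_n^2]\le Cn^{4/3}$ this gives tightness. The almost sure statement
follows from the Borel--Cantelli lemma along $n=2^j$ and the monotonicity of $R_n$.
\end{proof}

\section{Proofs for the diluted walk}

\subsection{Excursions}

Consider a half-line of cells $1,2,\dots$ with i.i.d.\ values $G=(G_1,G_2,\dots)$ of law
$\gamma$. An \emph{excursion} starts when the walker enters cell $1$ from the left, and ends
when it leaves cell $1$ to the left. We run excursions one after the other, each in the
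environment left by the previous one. Let $T_n$ be the number of collisions in the first $n$
excursions. We write $E_G$ for the expectation given $G$. A half-line extending to the left is
brought to this form by reflection, and its quantities carry a tilde.

Each cell uses its own random numbers. Let $\cF_j$ be generated by the values and random
numbers of the first $j$ cells. Lemma~\ref{lem:cell} in the appendix describes a single cell
through a Markov kernel $\sK$, which converges to $\gamma_y$ at a geometric rate $\rho$.

\begin{lemma}\label{lem:RK}
Let $N_0=n$, and for $j\ge1$ let $N_j$ be the number of exits of cell $j$ to the right before
its $N_{j-1}$-th exit to the left. Let $G_j'$ be its value after that exit, with $N_j=0$ and
$G_j'=G_j$ if $N_{j-1}=0$. Then:
\begin{enumerate}
\item[(a)] $N_j=N_{j-1}+\half(G_j-G'_j)$, and the $G'_j$ are i.i.d.\ with law $\gamma$.
\item[(b)] $(N_j)$ is an $(\cF_j)$-martingale with uniformly sub-Gaussian increments, and
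$\p[N_j<N_{j-1}|\cF_{j-1}]\ge c$ on $\{N_{j-1}\ge1\}$.
\item[(c)] $T_n=\sum_{j\ge1}(N_{j-1}+N_j)$ is almost surely finite, and $G'$ is the
environment after $n$ excursions.
\end{enumerate}
\end{lemma}

\begin{proof}
The recursion is Lemma~\ref{lem:cell}(i). Given $\cF_{j-1}$ and $G_j$, the law of $G_j'$ is
$\sK^{N_{j-1}}(G_j,\cdot)$. Since $\sK$ preserves $\gamma$, both $G_j$ and $G_j'$ have law
$\gamma$ given $\cF_{j-1}$. This proves (a) and the first part of (b). Given $N_{j-1}=m\ge1$,
the probability that $G'_j>G_j$ is positive. By Lemma~\ref{lem:cell}(iii) it has a positive
limit as $m\to\infty$. This completes (b).

A nonnegative martingale converges, so by (b) the sequence $N_j$ is absorbed at $0$. Hence the
first $n$ excursions end, and during them cell $j$ is left $N_{j-1}$ times to the left and
$N_j$ times to the right.
\end{proof}

Let $y_0,y_1,\dots$ be the cells of the successive collisions. Define
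\[
\cP f(G)=E_G\big[\theta^{T_1}f(G')\big],\qquad
u=\lambda E_G\sum_{k<T_1}\theta^ky_k,\qquad v=1-\cP1,
\]
where $G'$ is the environment after one excursion. By Lemma~\ref{lem:RK}, $\cP$ is a positive
contraction in $L^1$ and in $L^2$. Also $0\le u\le1/\lambda$ and $\lambda\le v\le1$. Set
\[
\Phi(n)=\cP^n1=E_G\,\theta^{T_n},\qquad
U(i)=\cP^{i-1}u=\lambda E_G\sum_{T_{i-1}\le k<T_i}\theta^ky_k,
\]
and $\Phi(n)=1$ for $n\le0$. Then $\Phi$ is nonincreasing in $n$, and
$\Phi(i-1)-\Phi(i)=\cP^{i-1}v$ for $i\ge1$. In particular,
\begin{equation}\label{eq:contract}
\|U(i)\|\le\|u\|,\qquad \|\Phi(m)-\Phi(n)\|\le|m-n|\,\|v\|.
\end{equation}
The natural scale for the number of excursions is $\lambda^{-1/3}$. We use the slightly larger
cutoff $L=\lambda^{-0.335}$.

\begin{lemma}\label{lem:tails}
We have $\esp v\le C\lambda^{1/3}$. For $n\ge L/2$, we have
$\|\Phi(n)\|\le C\exp(-cn^{0.004})$.
\end{lemma}

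\begin{proof}
Take $N_0=1$ and $K=\lambda^{-1/3}$, and let $\tau$ be the first $j$ with $N_j\notin[1,K)$.
Then $\p[N_\tau\ge K]\le1/K$. Let $f(x)=x^2$ on $[0,K]$ and $f(x)=2Kx-K^2$ for $x>K$. This
function is convex and $f(x)\le2Kx$. By Lemma~\ref{lem:RK}(b), on $\{j\le\tau\}$,
\[
\esp[f(N_j)-f(N_{j-1})|\cF_{j-1}]\ge\p[N_j<N_{j-1}|\cF_{j-1}]\ge c.
\]
Hence $c\,\esp\tau\le2K$. On $\{N_\tau=0\}$ we have $T_1\le2K\tau$. So
$\esp v\le K^{-1}+2\lambda K\esp\tau\le C\lambda^{1/3}$.

Now take $N_0=n\ge L/2$ and $k=\lfloor n^{1.99}\rfloor$. By the maximal inequality for
sub-Gaussian martingales, $N_j\ge n/2$ for all $j\le k$, except with probability
$Ce^{-cn^2/k}\le C\exp(-cn^{0.01})$. In that case
$\lambda T_n\ge\lambda nk\ge cn^{0.004}$. We conclude using $\|\Phi(n)\|^2\le\esp\Phi(n)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:diluted}}

Let $D=\langle\sigma,g\rangle$. Since $\sigma=g-\theta P_0g$ and $\|P_0g\|=\|\Pi g\|$,
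\[
D\ge\|g\|^2-\theta\|g\|\,\|\Pi g\|\ge\lambda\|g\|^2+\tfrac\theta2\|g-\Pi g\|^2.
\]
It remains to prove that $D\le C\lambda^{-1/3}$.

Start the diluted walk from $\mu$, just after a collision at cell $Y_0=0$. Let
$Y_1,Y_2,\dots$ be the cells of the next collisions. Then $g=\esp[Y_\vartheta|\omega]$, and
Lemma~\ref{lem:CVTV} gives
\begin{equation}\label{eq:Dvar}
\esp[Y_\vartheta^2]\le2D/\lambda.
\end{equation}
Suppose that $\sigma=+1$. The walker alternates between excursions into the cells $1,2,\dots$
and into the cells $0,-1,\dots$, starting with the former. Given the environment, the two
families of excursions are independent. Therefore
\[
g=\sum_{i\ge1}U(i)\tilde\Phi(i-1)-\sum_{i\ge1}\tilde U(i)\Phi(i)+e,\qquad 0\le e\le1.
\]
The term $e$ appears because the $j$-th cell on the left has position $1-j$. The first sum
equals $\esp[\max(Y_\vartheta,0)|\omega]$.

Put $a_i=\esp U(i)$ and $b_i=\esp[\Phi(i-1)-\Phi(i)]$. Both sequences are nonnegative and
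nonincreasing, $b_1=\esp v$, and $\sum_ib_i\le1$. By reflection symmetry,
$D=\esp[g|\sigma=1]$ and $\esp[Y_\vartheta^2|\sigma=1]=\esp[Y_\vartheta^2]$. The two
half-lines are independent, so
\[
D\le1+\sum_ia_ib_i,\qquad \sum_ia_i\,\esp\Phi(i-1)\le\|Y_\vartheta\|.
\]
Let $I=\lfloor1/(2b_1)\rfloor+1$. For $i\le I$ we have
$\esp\Phi(i-1)\ge1-(i-1)b_1\ge\half$. Hence
\[
\sum_ia_ib_i\le b_1\sum_{i\le I}a_i+a_I\le\Big(b_1+\frac1I\Big)\sum_{i\le I}a_i
\le6b_1\|Y_\vartheta\|.
\]
By \eqref{eq:Dvar} and Lemma~\ref{lem:tails}, $D\le1+C\lambda^{1/3}(D/\lambda)^{1/2}$. Since
$D$ is finite, $D\le C\lambda^{-1/3}$.\qed

\subsection{Regularity in the number of excursions}

Write $\Theta=1-\Phi$ and $\nabla^2\Phi(n)=\Phi(n+1)-2\Phi(n)+\Phi(n-1)$.

After many collisions a cell has forgotten its initial value, apart from the parity. We will
therefore compare $N_j$ with $N_0+S_j$, where $S_j=\xi_1+\dots+\xi_j$ and
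$\xi_i=\half(G_i-G_i^\circ)$. Here the $G_i^\circ$ are independent given $G$, with laws
$\gamma_{G_i}$. The $\xi_i$ are i.i.d., centered and sub-Gaussian. By
Lemma~\ref{lem:cell}(iii), the two sequences can be coupled one cell at a time so that
\begin{equation}\label{eq:couple}
\p\big[N_j-N_{j-1}\ne\xi_j\,\big|\,\text{cells }1,\dots,j-1\big]\le C\rho^{N_{j-1}}.
\end{equation}

We first improve the linear bound in \eqref{eq:contract} by a power.

\begin{lemma}\label{lem:growth}
We have $\|\Theta(n)\|\le Cn^{7/8}\|v\|$ for all $n\ge1$. Moreover $\|v\|\ge c\lambda^{0.3}$.
\end{lemma}

\begin{proof}
Run two copies of the excursions in the same initial environment, independently given $G$.
Then
\[
\|\Theta(n)\|^2=\esp\big[(1-\theta^{T_n})(1-\theta^{T_n'})\big].
\]
Fix an integer $M\ge2$, and let $J$ be the first $j$ with $\min(N_j,N_j')\ge Mn$. If
$J<\infty$, each copy makes at least $Mn$ excursions into the cells beyond $J$. These cells
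are independent of the first $J$. Hence
\begin{equation}\label{eq:submult}
\|\Theta(n)\|^2\ge\p[J<\infty]\,\|\Theta(Mn)\|^2.
\end{equation}
The probability here does not depend on $\lambda$.

The steps $\xi_i,\xi_i'$ of the two copies share $G_i$. They have variance $\half\esp G_1^2$
and covariance $\frac14\esp G_1^2$, so their correlation is $\half$. Let $B$ be a planar
Brownian motion with this covariance, started at $(1,1)$. By \eqref{eq:couple} and Donsker's
theorem,
\[
\liminf_{n\to\infty}\p[J<\infty]\ge
\p\big[B\text{ enters }(M,\infty)^2\text{ before leaving }(0,\infty)^2\big].
\]
A linear map turns $B$ into a standard Brownian motion and the quadrant into a wedge of
opening $2\pi/3$. The conformal map $z\mapsto z^{3/2}$ shows that this motion reaches the
middle third of the arc of radius $r$, before the sides of the wedge, with probability at
least $cr^{-3/2}$ for large $r$. Taking $r=CM$, the right-hand side above is at least
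$cM^{-3/2}$.

Choose $M$ with $cM^{-3/2}>M^{-7/4}$. By \eqref{eq:submult} there is $n_0$, independent of
$\lambda$, such that $\|\Theta(Mn)\|\le M^{7/8}\|\Theta(n)\|$ for $n\ge n_0$. Since
$\|\Theta(n_0)\|\le n_0\|v\|$ and $\Theta$ is nondecreasing, the first claim follows.

By Lemma~\ref{lem:tails}, $\|\Theta(\lceil L\rceil)\|\ge\half$ when $\lambda_0$ is small.
Hence $\|v\|\ge cL^{-7/8}\ge c\lambda^{0.3}$.
\end{proof}

The next lemma is the main estimate.

\begin{lemma}\label{lem:second}
We have $\sum_{n\in\ze}\|\nabla^2\Phi(n)\|\le C\|v\|$.
\end{lemma}

\begin{proof}
The terms with $n<0$ vanish, and those with $n=0,1$ are at most $2\|v\|$. By
Lemma~\ref{lem:tails}, the terms with $n>L$ sum to at most $C\lambda\le C\|v\|$. So it
suffices to prove that
\begin{equation}\label{eq:second}
\|\nabla^2\Theta(n)\|\le Cn^{-1.05}\|v\|,\qquad 2\le n\le L.
\end{equation}
Fix such an $n$ and let $k=\lfloor n^{1.99}\rfloor$. Note that $k\le\lambda^{-2/3}$. Let
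$\Phi_k$ and $\Theta_k$ refer to the half-line of cells beyond $k$. They are independent of
the first $k$ cells.

\smallskip
\emph{Step 1: replacing $N_j$ by a random walk.} Let $m\in\{n-1,n,n+1\}$ and $N_0=m$. By
Lemma~\ref{lem:RK},
\[
\Theta(m)=E_G\big[1-\theta^H\Phi_k(N_k)\big],\qquad H=\sum_{j=1}^k(N_{j-1}+N_j).
\]
Replacing $N_j$ by $m+S_j$ turns $H$ into $2km+A$, where
$A=\sum_{i=1}^k(2(k-i)+1)\xi_i$. Define
\[
\hat\Theta(m)=E_G\big[1-\theta^{2km+A}\Phi_k(m+S_k)\big].
\]
Since $\lambda^2k^3\le1$ and the $\xi_i$ are centered and sub-Gaussian,
$\esp\,\theta^{8A}\le C$.

The walk $m+S_j$ stays above $n/4$ for $j\le k$, except with probability $Ce^{-cn^2/k}$. By
\eqref{eq:couple}, $N_j=m+S_j$ for all $j\le k$ outside an event $\mathcal B$ with
$\p[\mathcal B]\le C\exp(-cn^{0.01})$. This event depends only on the first $k$ cells. On
$\mathcal B$ we bound the two integrands by
\[
\lambda H+\Theta_k(N_k)\qquad\text{and}\qquad
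(1+\theta^A)\big(2\lambda|2km+A|+\Theta_k(m+S_k)\big).
\]
We integrate over the cells beyond $k$ using $\|\Theta_k(j)\|\le|j|\,\|v\|$. The variables
$H$, $A$, $N_k$ and $S_k$ have $L^8$ norms at most $Cn^3$, and $\lambda\le\|v\|$. So Jensen's
and H\"older's inequalities give
\begin{equation}\label{eq:approx}
\|\Theta(m)-\hat\Theta(m)\|\le Cn^3\,\p[\mathcal B]^{1/4}\|v\|\le Cn^{-2}\|v\|.
\end{equation}

\smallskip
\emph{Step 2: smoothing.} Let $W=E_G\theta^A$, so that $\|W\|\le C$. Let $q$ be the law of
$S_k$ given $G$, tilted by $\theta^A/W$. Then
\[
\hat\Theta(m)=1-\theta^{2km}W+\theta^{2km}w(m),\qquad
w(m)=W\sum_sq(s)\,\Theta_k(m+s).
\]
Given $G$, the weights of $\xi_i$ on $\ze$ are proportional to $e^{-\beta(s-G_i/2)^2}$. The
tilt keeps the $\xi_i$ independent and only moves the centers. Thus $q$ is a convolution of
$k$ log-concave laws on $\ze$, each with all atoms at most $1-c$.

The Kolmogorov--Rogozin inequality \cite{Pe} states that a convolution of $k$ laws on $\ze$
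with atoms at most $1-c$ has atoms at most $Ck^{-1/2}$. Since $q$ is log-concave, it is
unimodal, and $\sum_s|\nabla q(s)|=2\max q\le Ck^{-1/2}$. Splitting the convolution into two
halves gives $\sum_s|\nabla^2q(s)|\le Ck^{-1}$.

Let $r\in\{0,1,2\}$, and let $\nabla^rw$ be an $r$-th difference of $w$ formed from the points
$n-1,n,n+1$. We move the differences onto $q$ and apply Lemma~\ref{lem:growth} to $\Theta_k$.
Given $G_1,\dots,G_k$, the $L^2$ norm of $\nabla^rw$ is then at most
\[
C\|v\|\,W\sum_s|\nabla^rq(s)|\,(n+|s|)^{7/8}
\le C\|v\|\Big(Wk^{-r/2}n^{7/8}+E_G\big[\theta^A|S_k|\,;\,|S_k|>n\big]\Big).
\]
The last expectation has $L^2$ norm at most $Cn\exp(-cn^{0.01})$. Therefore
$\|\nabla^rw\|\le Ck^{-r/2}n^{7/8}\|v\|$.

Each difference of $m\mapsto\theta^{2km}$ produces a factor at most $2\lambda k\le2k^{-1/2}$.
By the Leibniz rule,
\[
\|\nabla^2\hat\Theta(n)\|\le C\lambda^2k^2+Ck^{-1}n^{7/8}\|v\|.
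\]
Here $k^{-1}n^{7/8}\le Cn^{-1.05}$. Also, by Lemma~\ref{lem:growth},
\[
\lambda^2k^2\le n^{-1.05}\lambda^2L^{5.03}\le n^{-1.05}\lambda^{0.3}\le Cn^{-1.05}\|v\|.
\]
Together with \eqref{eq:approx}, this proves \eqref{eq:second}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:flip}}

We compare both kinds of turns with the product $\|u\|\,\|v\|$. The proposition is immediate
from the next two lemmas.

\begin{lemma}
We have $\|g-\Pi g\|\ge c\,\|u\|\,\|v\|$.
\end{lemma}

\begin{proof}
Consider the states $\omega^+$ and $\omega^-$ just after a collision at cell $0$. We use the
half-lines $1,2,\dots$ and $-1,-2,\dots$. The successive exits from cell $0$ form a word in
the letters $\mathsf R,\mathsf L$, which is independent of the excursions. Let $\kappa_i$ be
the number of $\mathsf L$'s before the $i$-th $\mathsf R$, and $\tilde\kappa_i$ the number of
$\mathsf R$'s before the $i$-th $\mathsf L$. Consecutive excursions are separated by one
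collision at cell $0$. Thus
\[
g=E\Big[\sum_{i\ge1}\theta^{i-1+\kappa_i}U(i)\tilde\Phi(\kappa_i)
-\sum_{i\ge1}\theta^{i-1+\tilde\kappa_i}\tilde U(i)\Phi(\tilde\kappa_i)\Big],
\]
where $E$ averages over the word.

The word starts with $\mathsf R$ for $\omega^+$ and with $\mathsf L$ for $\omega^-$. In both
cases, after $a$ letters $\mathsf R$ and $b$ letters $\mathsf L$, the next letter is
$\mathsf R$ with probability $p(Z-2a+2b)$. Run the two lattice paths $(a,b)$ independently
until they meet, and together afterwards. They cannot cross, so $\kappa_i^+\le\kappa_i^-$ and
$\tilde\kappa_i^+\ge\tilde\kappa_i^-$ for all $i$. Moreover $\kappa_1^+=0$ and
$\kappa_1^-\ge1$. Every term of $g(\omega^+)-g(\omega^-)$ is therefore nonnegative. Keeping
only the first one,
\[
g(\omega^+)-g(\omega^-)\ge u\,\big(1-\theta\tilde\Phi(1)\big)\ge u\,\tilde v.
\]
The variables $Z$, $u$ and $\tilde v$ are independent under $\mu$. Hence
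\[
\|g-\Pi g\|^2=\esp\big[p(Z)(1-p(Z))\,(g(\omega^+)-g(\omega^-))^2\big]
\ge c\,\|u\|^2\|v\|^2.\qedhere
\]
\end{proof}

\begin{lemma}
We have $\|h-\Pi h\|\le C(1+\|u\|\,\|v\|)$.
\end{lemma}

\begin{proof}
In $h=S\Pi g$ the walker starts halfway between two cells. We label them $0$ and $1$, so that
$G_0=\zeta(-\frac32)+\zeta(-\half)$ and $G_1=\zeta(\half)+\zeta(\frac32)$. Let
$Y_0\in\{0,1\}$, $Y_1$, $Y_2,\dots$ be the cells of the successive collisions. Then
\[
h=\theta^{-1}(F-Y_0),\qquad F=\lambda\sum_{k\ge0}\theta^k\,\esp[Y_k|\omega].
\]
The flip replaces $(\sigma,G_0,G_1)$ by $(-\sigma,G_0+\sigma,G_1+\sigma)$ and leaves the other
cells unchanged. It preserves $Q=\sigma+G_0+G_1$.

Fix $(\sigma,G_0,G_1)$ and put $\Gamma=e^{|G_0|+|G_1|}$. For the rest of the proof, norms are
taken over the other cells. We will show that
\begin{equation}\label{eq:goal}
\|F(\omega)-F(\omega^*)\|\le C\Gamma^C(1+\|u\|\,\|v\|).
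\end{equation}
This suffices, because $|h-\Pi h|(\omega)\le|h(\omega)-h(\omega^*)|$ and $\Gamma$ has all
moments.

\smallskip
\emph{Step 1: decomposition.} We use the half-lines $2,3,\dots$ and $-1,-2,\dots$. When the
$m$-th excursion to the right begins, let $\kappa_m$ be the number of completed excursions to
the left, and let $\iota_m$ be the number of collisions so far at cells $0$ and $1$. These
variables depend only on those two cells. With $E$ the expectation over their random numbers,
\[
F=F_{\mathsf R}-F_{\mathsf L}+e,\qquad
F_{\mathsf R}=\sum_{m\ge1}U(m)\,E\big[\theta^{\iota_m}\tilde\Phi(\kappa_m)\big],
\]
where $0\le e\le1$ and $F_{\mathsf L}$ is the reflection of $F_{\mathsf R}$. By symmetry it is
enough to prove \eqref{eq:goal} for $F_{\mathsf R}$. The two half-lines are independent, so
the norm of a product of a right and a left quantity is the product of the norms.

\smallskip
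\emph{Step 2: the law of $\kappa_m$.} Cell $1$ is first entered from the left. Let $y$ be its
value after its $m$-th exit to the right. By Lemma~\ref{lem:cell}(ii), it has by then been
left $l=m-1+\half(y-G_1)$ times to the left. Cell $0$ is first entered from the right, and has
by then been left $n=l+\half(1-\sigma)$ times to the right. Apply Lemma~\ref{lem:cell}(i) to
its reflection. This gives $\kappa_m=n+\half(-G_0-y')$, where $y'$ has law $\sK^n(-G_0,\cdot)$
given $y$. Thus
\begin{equation}\label{eq:kappa}
\kappa_m=m-\half(Q+1)+J_m,\qquad J_m=\half(y-y'),\qquad \iota_m=m+l+n+\kappa_m.
\end{equation}
By Lemma~\ref{lem:cell}, both $Ee^{|y|}$ and $Ee^{|y'|}$ are at most $C\Gamma$. Hence
\begin{equation}\label{eq:moments}
E[\iota_m^2]\le C\Gamma^Cm^2,\qquad P[\kappa_m<m/2]\le C\Gamma^Ce^{-cm}.
\end{equation}
Let $q_\omega$ be the law of $\half(y-y')$ when $y$ and $y'$ are independent with laws
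$\gamma_{G_1}$ and $\gamma_{G_0}$. Since $\rho>1/e$, we have
$\rho^n\le\rho^{m-1}e^{(|y|+|G_1|)/2}$. Applying Lemma~\ref{lem:cell}(iii) first to $y'$ and
then to $y$, we get
\begin{equation}\label{eq:mix}
\sum_j(1+|j|)\,\big|P[J_m=j]-q_\omega(j)\big|\le C\Gamma^C\rho^m.
\end{equation}
The same bounds hold for $\omega^*$, with the same $Q$.

\smallskip
\emph{Step 3: two error terms.} We first remove the factor $\theta^{\iota_m}$. Use
$1-\theta^{\iota_m}\le\lambda\iota_m$, together with \eqref{eq:contract} and
\eqref{eq:moments}, and with Lemma~\ref{lem:tails} for $m>L$. The change in $F_{\mathsf R}$
has norm at most
\[
\lambda\|u\|\sum_mE\big[\iota_m\|\tilde\Phi(\kappa_m)\|\big]
\le C\Gamma^C\lambda L^2\|u\|\le C\Gamma^C\|u\|\,\|v\|.
\]
The last step uses $\lambda L^2=\lambda^{0.33}$ and Lemma~\ref{lem:growth}.

Next we replace the law of $J_m$ by $q_\omega$. Both are probability measures, so we may first
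subtract from $\tilde\Phi$ its value at an integer nearest to $m-\half(Q+1)$. By
\eqref{eq:contract} and \eqref{eq:mix}, the change has norm at most
$C\Gamma^C\|u\|\,\|v\|\sum_m\rho^m$.

\smallskip
\emph{Step 4: the change of parities.} Up to these errors,
$F_{\mathsf R}(\omega)-F_{\mathsf R}(\omega^*)$ equals
\[
\sum_{m\ge1}U(m)\sum_j\big(q_\omega(j)-q_{\omega^*}(j)\big)\,
\tilde\Phi\big(m-\half(Q+1)+j\big).
\]
The flip reverses both parities, so $q_\omega$ and $q_{\omega^*}$ live on the same lattice,
which is $\ze$ or $\ze+\half$. They are symmetric and have Gaussian tails. Their difference
thus has zero mass and zero mean, and it equals $\nabla^2b$ for a sequence $b$ with
$\sum_j|b(j)|\le C$. We sum by parts in $j$ and apply Lemma~\ref{lem:second}. The norm of the
last display is at most
\[
\|u\|\sum_j|b(j)|\sum_{n\in\ze}\|\nabla^2\Phi(n)\|\le C\|u\|\,\|v\|.
\]
This proves \eqref{eq:goal}.
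\end{proof}

\appendix

\section{Estimates on a single cell}

A cell is always re-entered from the side by which it was last left. Hence the values of $Z$
at its successive collisions form a Markov chain, whatever the other cells do. With
probability $p(Z)$ the walker exits to the right and $Z$ decreases by $2$. Otherwise it exits
to the left and $Z$ increases by $2$. Suppose that the cell has initial value $y$ and is first
entered from the left, so that the chain starts at $y+1$. Let $\sK(y,\cdot)$ be the law of the
value after the first exit to the left.

\begin{lemma}\label{lem:cell}
\begin{enumerate}
\item[(i)] The value $y_n$ after the $n$-th exit to the left has law $\sK^n(y,\cdot)$. The
number of exits to the right by then is $n+\half(y-y_n)$.
\item[(ii)] If $\hat y_m$ is the value after the $m$-th exit to the right, then $-\hat y_m$
has law $\sK^m(-y-2,\cdot)$. The number of exits to the left by then is
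$m-1+\half(\hat y_m-y)$.
\item[(iii)] The kernel $\sK$ preserves each $\gamma_y$. There is $\rho\in(1/e,1)$ such that,
for all $y\in\ze$ and $n\ge0$,
\[
\sum_{y'}e^{|y'|}\,\big|\sK^n(y,y')-\gamma_y(y')\big|\le Ce^{|y|}\rho^n.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
After $a$ exits to the right and $b$ exits to the left, the chain is at $y+1-2a+2b$. The value
of the cell is this number minus $1$ if the last exit was to the left, and plus $1$ if it was
to the right. The strong Markov property gives (i), and the symmetry $Z\mapsto-Z$ gives (ii).

On each parity class, the chain $Z$ is reversible for the finite measure
$e^{-\beta(z-1)^2/4}+e^{-\beta(z+1)^2/4}$. The stationary flux from $z$ to $z+2$ is
$e^{-\beta(z+1)^2/4}$, and this step leaves the value $z+1$. So the chain observed at its
upward steps preserves $\gamma_y$.

Explicitly, for $j\ge0$,
\[
\sK(y,y+2-2j)=\big(1-p(y+1-2j)\big)\prod_{i<j}p(y+1-2i).
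\]
This kernel is irreducible and aperiodic on each parity class. Let $\mathcal V(y)=e^{|y|}$.
Using $p(z)\le e^{\beta z}$ and $1-p(z)\le e^{-\beta z}$, we see that $\sK\mathcal V$ is
finite, and that $\sK\mathcal V/\mathcal V$ tends to $e^{-2}$ as $y\to-\infty$ and to $0$ as
$y\to+\infty$. Hence $\sK\mathcal V\le\half\mathcal V$ outside a finite set. For an
irreducible aperiodic chain on a countable space, this drift condition implies geometric
convergence in the $\mathcal V$-weighted total variation norm, with a prefactor proportional
to $\mathcal V(y)$ \cite[Theorem 15.0.1]{MT}. Increasing $\rho$ if necessary gives (iii).
\end{proof}

\end{document}
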